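\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Al}{\mathbb A}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\di}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbin{\square}}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\qed}{\quad$\blacksquare$\medskip}

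\begin{document}

\begin{center}{\Large\bf Meixner's problem in any dimension:\\[2mm]
Jacobi fields and the classification of their spectral measures}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We determine all probability measures, in finite or infinite dimensions, which have a Laplace transform near zero and whose orthogonal polynomials have a generating function of exponential type. These are the spectral measures of Jacobi fields of Meixner's type with arbitrary, possibly nonlocal, coefficients. No independence is assumed. Every such measure is the law of an independent sum of a Gauss--Poisson process, a noise with vector-valued Pascal, gamma or Meixner fibres, and countably many binomial and Wishart processes. All these sums occur, and the hypothesis on the Laplace transform cannot be dropped. In finite dimensions this solves Letac's problem: every natural exponential family with quadratic variance function is a product of simple quadratic families and Wishart families.
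\end{abstract}

\section{Introduction}

In 1934, Meixner \cite{Me} found all systems of orthogonal polynomials on $\R$ with a generating function of the form $f(z)\exp(x\Psi(z))$. Their orthogonality measures are the Gaussian, Poisson, gamma, Pascal and Meixner distributions. If finite support is allowed, the binomial distribution must be added. The same six laws generate the exponential families whose variance is a polynomial of degree at most two in the mean \cite{Mo}.

Lytvynov \cite{Ly1}, extending the gamma case \cite{KL}, carried these polynomials over to the dual $\D'$ of $\D=C_0^\infty(X)$, where $X$ is a manifold. His main theorem identifies the spectral measure of the Jacobi field
\begin{equation}\label{field}
\di_x^\dag+\lambda\di_x^\dag\di_x+\di_x+\di_x^\dag\di_x\di_x
\end{equation}
as a Pascal, gamma or Meixner noise, according as $|\lambda|>2$, $|\lambda|=2$ or $|\lambda|<2$. These noises, together with the Gaussian and Poisson ones, were later characterized among scalar processes with independent values; see \cite{BLM,Ly2} and the account in \cite{BLR}. Without independence, even a partial description of the orthogonal Sheffer sequences on $\D'$ is posed as an open problem in \cite[Sect.~1]{FKLO}.

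On $\R^n$, the question is equivalent \cite{Po} to Letac's problem \cite{Le1} of classifying the natural exponential families with quadratic variance function. Casalis settled two cases. Homogeneous quadratic variance functions give the Wishart families on symmetric cones \cite{C1}. Variance functions whose quadratic part is a multiple of $m\otimes m$, called simple, give $2n+4$ types \cite{C2}. See \cite{Le2} for an overview. Recently, Catrina, Derdzinski and Stan \cite{CDS} solved, by means of Jordan algebras, the equation satisfied by the Laplace transforms of $1$-Meixner vectors. Sakamoto \cite{Sa} realized the simple types as quotients of K\"ahler space forms. To our knowledge, the general problem has remained open even in finite dimensions.

In this paper we solve it in every dimension (Theorem~\ref{main}). We assume only that each linear functional has an exponential moment. The coefficients of the Jacobi field need not be local or bounded, and the generating function may be a formal series. Independence is a conclusion of the theorem. The measures of \cite{Ly1} are recovered as noises with one-dimensional fibres.

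The proof rests on the observation that the coefficient of the double annihilation term is a Jordan triple product. In finite dimensions it is the Hessian curvature tensor, cf.\ \cite{Sa}. Several ideas are borrowed. The use of tripotents follows Loos \cite{Lo} and Kaup \cite{Ka}, though our triple product is not assumed bounded. Lemma~\ref{centre}(ii) imitates Kaplansky's density theorem. The vanishing of the tensor $D$ in Section~\ref{neutral} is a version of the vanishing of second prolongations \cite{KN}.

Section~\ref{statement} contains the main result. In Section~\ref{generating} we derive algebraic identities from the generating function. In Section~\ref{triple} we decompose the triple product into irreducible fibres. In Section~\ref{neutral} we show that the neutral operators respect this decomposition, and we treat the fibres of higher rank. Section~\ref{measures} treats the remaining fibres and completes the proof.

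\section{Meixner's Jacobi fields and their spectral measures}\label{statement}

Let $\Phi$ be a real vector space. A {\it process} is a family $(\omega_\xi)_{\xi\in\Phi}$ of centered real random variables depending linearly on $\xi$. The main example is $\omega_\xi=\la\omega,\xi\ra$, $\xi\in\D$, under a measure on $\D'$. We suppose that the covariance $(\xi,\eta):=\E\,\omega_\xi\omega_\eta$ is an inner product with separable completion $H$. The process then extends to an isometry $h\mapsto\omega_h$ from $H$ into $L^2$. Our integrability hypothesis is
\begin{equation}\tag{E}
\text{for each $\xi\in\Phi$ there is $\eps>0$ with }\E\,e^{\eps|\omega_\xi|}<\infty .
\end{equation}
Put $k(\theta):=\log\E\,e^{\omega_\theta}$. The terms of a formal series on $\Phi$ are understood to be diagonals of multilinear maps. Neither continuity nor convergence is required.

\begin{definition}\rm
A process is of {\it Meixner's type} if there is a formal $\Phi$-valued series $\Psi(u)=u+\Psi_2(u)+\cdots$ such that the polynomials defined by
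\begin{equation}\label{gen}
G(u):=\exp\big(\omega_{\Psi(u)}-k(\Psi(u))\big)=\sum_{n\ge0}\frac{P_n(u)}{n!}
\end{equation}
satisfy $\E\,P_n(u)P_m(v)=0$ for all $u,v\in\Phi$ and $n\ne m$.
\end{definition}

Given a bilinear product $a\circ b$ and a trilinear product $[a,b,c]=[c,b,a]$ on $\Phi$, we set
$$V_\xi(u):=\xi+\xi\circ u+[u,\xi,u].$$
The following is well known in finite dimensions, cf.\ \cite{Po}.

\begin{proposition}\label{equiv}
The following conditions are equivalent.

{\rm(a)} The process is of Meixner's type.

{\rm(b)} There are products as above and a formal $\Phi$-valued series $M$ such that
\begin{equation}\label{var}
k'(\theta)\xi=(M(\theta),\xi),\qquad M'(\theta)\xi=V_\xi(M(\theta)).
\end{equation}

{\rm(c)} Let $P_n(u_1,\dots,u_n)$ be the component of $\omega_{u_1}\cdots\omega_{u_n}$ orthogonal to the polynomials of lower degree, and $P_n(u):=P_n(u,\dots,u)$. There are products as above such that
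\begin{align}
\omega_\xi P_n(u)={}&P_{n+1}(\xi,u,\dots,u)+nP_n(\xi\circ u,u,\dots,u)\notag\\
&+n(\xi,u)P_{n-1}(u)+n(n-1)P_{n-1}([u,\xi,u],u,\dots,u).\label{jac}
\end{align}
\end{proposition}

Formula \eqref{jac} is the general Jacobi field of Meixner's type, and the law of the process is its spectral measure. The field \eqref{field} corresponds to $\xi\circ u=\lambda\xi u$ and $[u,\xi,u]=\xi u^2$.

We now list four classes of processes. In each case the Hilbert space is to be given the covariance inner product, which is equivalent to the one displayed.

\medskip\noindent{\bf(G) Gauss--Poisson processes.} Here $H=H_G\oplus L^2(Y,\nu)$, where $H_G$ is a Hilbert space and $\nu$ is $\sigma$-finite. The function $k$ is
$$k_0(g,\varphi):=\tfrac12\|g\|^2+\int(e^\varphi-1-\varphi)\,d\nu .$$

\noindent{\bf(B) Binomial processes.} Here $H=L^2(Y,\pi)\ominus\R$ for a probability measure $\pi$, and $k(\varphi)=N\log\int e^\varphi\,d\pi$ with $N\in\N$.

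\medskip\noindent{\bf(W) Wishart processes.} Here $H$ is a simple Euclidean Jordan algebra of rank $r\ge2$ with Peirce constant $d$. We also allow the Jordan algebra of self-adjoint Hilbert--Schmidt operators on $\ell^2$ over $\R$, $\C$ or $\mathbb H$, with $r=\infty$ and $d=1,2,4$. We put
\begin{equation}\label{gind}
k(\theta)=w\sum_{n\ge2}\frac{\operatorname{tr}\theta^n}n,\qquad
w\in\{jd/2:1\le j<r\}\cup\big((r-1)d/2,\infty\big).
\end{equation}
These processes exist by Gindikin's theorem \cite[Ch.~VII]{FK}. For $r=\infty$ they are built from their finite corners.

\medskip\noindent{\bf(M) Meixner noises.} Consider the following functions:
\begin{align*}
\text{(M1)}\quad&\Lambda(\varphi)=1-\int(e^\varphi-1)\,d\nu&&\text{on }L^2(\nu),\\
\text{(M2)}\quad&\Lambda(s,g,\varphi)=1-s-k_0(g,\varphi)&&\text{on }\R\oplus H_G\oplus L^2(\nu),\\
\text{(M3)}\quad&\Lambda(s,\varphi)=(1+\nu(Y))\frac{\cos(s+\alpha)}{\cos\alpha}-\int e^\varphi\,d\nu&&\text{on }\R\oplus L^2(\nu).
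\end{align*}
The measure $\nu$ is finite in (M1) and (M3), and $|\alpha|<\pi/2$. For every $t>0$, $\Lambda^{-t}$ is a Laplace transform. In (M1) and (M2), run a Poisson or Gauss--Poisson process up to a gamma time of shape $t$; in (M2), record that time as well. In (M3), expand in powers of $\int e^\varphi d\nu$. This gives $n$ independent points and a Meixner variable of shape $t+n$, with $n$ negative binomial.

The centered, infinitely divisible process obtained from $\Lambda^{-1}$ will be called a {\it fibre process}. Let $(X,\sigma)$ be a $\sigma$-finite measure space, possibly with atoms. Let $(H_x)$ be a measurable field of Hilbert spaces carrying fibre processes with cumulant transforms $k_x$. Assume that $k_x(ih(x))$ is measurable for each measurable section $h$. The {\it Meixner noise} is the process on $\int^\oplus H_x\,\sigma(dx)$ with
$$\E\,e^{i\omega_h}=\exp\int_Xk_x(ih(x))\,\sigma(dx).$$

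\begin{theorem}\label{main}
Let $\omega$ be a process of Meixner's type satisfying {\rm(E)}. Then $H$ is an orthogonal sum of closed subspaces on which the restrictions of $\omega$ are mutually independent. Up to unitary identifications, these restrictions are at most one Gauss--Poisson process, at most one Meixner noise, and at most countably many binomial and Wishart processes.

Conversely, every such independent sum is of Meixner's type and satisfies {\rm(E)} on a suitable dense subspace of its Hilbert space.
\end{theorem}

\begin{corollary}
Up to an affine transformation, every natural exponential family on $\R^n$ with quadratic variance function is a product of simple quadratic families and Wishart families on irreducible symmetric cones.
\end{corollary}

\pf A centered member of the family satisfies (E) and \eqref{var}. Since $\dim H<\infty$, the measure $\sigma$ consists of finitely many atoms. For (G), (B) and a single atom of (M), the vector $[u,\xi,u]$ is a fixed multiple of $(u,\xi)u$; see Section~\ref{measures}. So these factors are simple.\qed

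\begin{remark}\rm
For $H_x=\R$, the cases (M1)--(M3) give the Pascal, gamma and Meixner noises of \cite{Ly1}. In dimension $n$, the classes (G), (B), (M1), (M2), (M3) give $(n+1)+1+1+n+1$ types, in agreement with \cite{C2}. Theorem~\ref{main} classifies laws. We do not study the topologies of the admissible test spaces $\Phi\subset H$.
\end{remark}

\begin{remark}\rm
Condition (E) cannot be dropped. Let $Y$ be lognormal, let $\Phi$ consist of the polynomials with $\E\,\xi(Y)=0$, and put $\omega_\xi=\xi(Y)$. Then $G(u)=1+\omega_u$ has the form \eqref{gen}, and $\omega_a\omega_b\in\R+\omega_H$ for $a,b\in\Phi$. Suppose that $\omega$ were on our list, and take $u$ in the test space constructed in Section~\ref{measures}. Then $P_2(u)$ is orthogonal to all these products. By continuity in $a$ and then in $b$, it is orthogonal to $\omega_u^2$. Thus $P_2=0$, which singles out (B) with $N=1$. For that process $\R+\omega_H$ is the whole of $L^2$. But polynomials are not dense in $L^2$ of the lognormal law.
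\end{remark}

\section{The generating function}\label{generating}

\noindent{\it Proof of Proposition~\ref{equiv}}. Assume (a), and put
$$K(u,v):=k(\Psi(u)+\Psi(v))-k(\Psi(u))-k(\Psi(v)).$$
Since $e^K=\E\,G(u)G(v)$, we have $K=\sum_{n\ge1}K_n$ with $K_n$ of bidegree $(n,n)$, and $K_1=(u,v)$. The part of $K$ linear in $v$ gives $k'(\Psi(u))v=(u,v)$. So the first equation of \eqref{var} holds with $M:=\Psi^{-1}$. The part quadratic in $v$ gives
\begin{equation}\label{quad}
k''(\Psi(u))(v,v)=(v,v)-2(u,\Psi_2(v))+2K_2(u,v).
\end{equation}
Hence $M'(\Psi(u))\xi$ is a polynomial of degree at most two in $u$, which is (b).

Assume (b), and define $G$ by \eqref{gen} with $\Psi:=M^{-1}$. The vector field $V_\xi$ is the image of $\di_\xi$ under $M$, so
\begin{equation}\label{ode}
V_\xi G=(\omega_\xi-(\xi,u))G.
\end{equation}
Term by term, this is \eqref{jac}. Since $\E\,G=1$, repeated use of \eqref{jac} shows that $P_n$ is orthogonal to all polynomials of lower degree. This gives (c).

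Finally, (c) gives \eqref{ode} for $G:=\sum P_n/n!$. Invert $\xi\mapsto V_\xi(u)$ formally and integrate along rays. We find that $\log G$ is the sum of a scalar series and some $\omega_{\Psi(u)}$. As $\E\,G=1$, (a) follows.\qed

From now on $\omega$ is of Meixner's type and satisfies (E). Put $R(a,c;b,d):=([a,b,c],d)$.

\begin{lemma}\label{ident}
The form $(a\circ b,c)$ is totally symmetric. The form $R$ is symmetric in $a,c$, in $b,d$, and under exchange of the two pairs. Moreover,
\begin{gather}
\kappa_4(a,b,c,d):=(a\circ c,b\circ d)+2R(a,c;b,d)\quad\text{is totally symmetric},\label{gauss}\\
u\circ[a,b,c]=[u\circ a,b,c]-[a,u\circ b,c]+[a,b,u\circ c],\label{der}\\
[a,b,[u,v,c]]=[[a,b,u],v,c]-[u,[b,a,v],c]+[u,v,[a,b,c]].\label{jordan}
\end{gather}
\end{lemma}

\pf By \eqref{var}, $(a\circ b,c)$ and $\kappa_4$ are the third and fourth cumulants. By \eqref{quad}, $R(u,u;v,v)=2K_2(u,v)$, which gives the symmetries of $R$. Letting $V_\xi$ act in either variable of $K$, we get
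\begin{equation}\label{flow}
(V^u_\xi-V^v_\xi)K=(v-u,\xi).
\end{equation}
Its part of bidegree $(2,2)$ reads $R(\xi\circ u,u;v,v)=R(u,u;\xi\circ v,v)$. This polarizes to \eqref{der}.

The fields $V_\xi$ commute. The cubic part of this relation says that $[u,\eta,[u,\xi,u]]$ is symmetric in $\xi,\eta$. Hence $([u,\xi,u],[\eta,u,\zeta])$ is totally symmetric in $\xi,\eta,\zeta$. For $\{i,i',i''\}=\{j,j',j''\}=\{1,2,3\}$ put
$$t_{ij}:=([a_{i'},b_j,a_{i''}],[b_{j'},a_i,b_{j''}]).$$
Polarization in $u$ shows that the column sums of $(t_{ij})$ are equal. Exchanging $a$ and $b$, we see that so are the row sums. Thus all six sums coincide, and $t_{21}+t_{31}=t_{12}+t_{13}$. This is \eqref{jordan}, paired with $b_3$.\qed

Extend all products complex multilinearly to $\Phi_\C$, and put
$$\la a,b\ra:=(a,\bar b),\qquad\{a,b,c\}:=[a,\bar b,c],\qquad(a\bx b)c:=\{a,b,c\}=:Q(a,c)b.$$
Write $T_a:=a\bx a$, $Q_a:=Q(a,a)$ and $a^{(2n+1)}:=Q_a^na$. Note that $(a\bx b)^*=b\bx a$.

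The part of \eqref{flow} of bidegree $(n,n+1)$ is $\di^u_\xi K_{n+1}=\di^v_{[v,\xi,v]}K_n$. Define $u_1=u$, $v_1=v$, $u_{n+1}=[u,v_n,u]$ and $v_{n+1}=[v,u_n,v]$. By induction, $\di^u_\xi K_n=(\xi,v_n)$ and $\di^v_\xi K_n=(\xi,u_n)$. Euler's formula then gives
\begin{equation}\label{kernel}
\sum_{n\ge0}\frac{\E|P_n(u)|^2}{(n!)^2}=e^{K(u,\bar u)},\qquad K(u,\bar u)=\sum_{n\ge1}\frac1n\la u^{(2n-1)},u\ra .
\end{equation}

We draw two conclusions. First, the bihomogeneous components of $e^{K(u,\bar v)}$ are positive definite kernels. Regard $R$ as the Hermitian form on the algebraic symmetric square given by $R(a\odot c,b\odot d)=\la\{a,b,c\},d\ra$. Then the second component yields
\begin{equation}\label{pos}
\|F\|^2+R(F,F)\ge0 .
\end{equation}
Second, (E) gives $\|P_n(a)\|\le\|\omega_a^n\|\le C^nn!$. So $K(ta,t\bar a)$ converges for small $t$, and
\begin{equation}\label{rho}
\rho(a):=\limsup_n\|a^{(2n+1)}\|^{1/n}<\infty .
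\end{equation}

Call a symmetric bilinear form $\beta$ {\it admissible} if $\beta(y,[z,y,z])=\beta(z,[y,z,y])$ for all $y,z$. By \eqref{der} and \eqref{jordan}, the following forms in $y,z$ are admissible:
\begin{equation}\label{adm}
(v,y\circ z),\qquad R(a,y;b,z)+R(b,y;a,z).
\end{equation}

\begin{lemma}\label{orth}
If $\beta$ is admissible and $a\bx y=0$, then $\beta\big(y,\overline{a^{(3)}}\big)=0$.
\end{lemma}

\pf Polarization gives $\beta(y,[z,y',z])+\beta(y',[z,y,z])=2\beta(z,[y,z,y'])$. Take $z=\bar a$ and $y'=a$. The last two terms vanish.\qed

\section{The triple product}\label{triple}

By a {\it triple system} we mean a complex pre-Hilbert space with a product $\{a,b,c\}$ that is bilinear and symmetric in $a,c$ and antilinear in $b$, and that satisfies $(a\bx b)^*=b\bx a$, \eqref{pos}, \eqref{rho} and the Jordan identity
$$[a\bx b,u\bx v]=\{a,b,u\}\bx v-u\bx\{b,a,v\}.$$
Thus $\Phi_\C$ is a triple system. We denote the Hilbert completion of a triple system by $\HH$. We use freely the rules for powers and the Peirce calculus from \cite[\S\S2--5]{Lo}.

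\begin{lemma}\label{bound}
In a triple system, $\|T_a\|=\|Q_a\|=\rho(a)$.
\end{lemma}

\pf Write $T=T_a$ and $Q=Q_a$. These operators commute, $T^na=Q^na$, and $Q_{a^{(2n+1)}}=Q^{2n+1}$. So both norms are at least $\rho(a)$. Fix $\rho>\rho(a)$ and a vector $y$.

Put $b=a^{(2n+1)}$. The Cauchy--Schwarz inequality for the form \eqref{pos} gives
$$\|Q^{n+1}y\|^2=|R(b\odot b,y\odot Qy)|\le C\big(|\la b^{(3)},b\ra|+\|b\|^4\big)^{1/2}\le C\rho^{2n},$$
with $C$ independent of $n$. The sequence $\|Q^ny\|$ is log-convex, so $\|Qy\|\le\rho\|y\|$.

Next put $S_0=1$ and $S_n=a^{(2n-1)}\bx a$. Then $S_{n+1}=2TS_n-Q^2S_{n-1}$. Thus formally $S_n=(\lambda^n+\lambda'^n)/2$, where $\lambda+\lambda'=2T$ and $\lambda\lambda'=Q^2$. Consequently
$$2S_n^2=S_{2n}+Q^{2n},\qquad T^n=2^{-n}\sum_j\binom njQ^{2\min(j,n-j)}S_{|n-2j|}.$$
We have $\la S_ny,y\ra=\la a^{(2n-1)},\{a,y,y\}\ra=O(\rho^n)$. Hence $\|S_ny\|=O(\rho^n)$ and $\|T^ny\|=O(\rho^n)$. Log-convexity gives $\|Ty\|\le\rho\|y\|$.\qed

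By \eqref{pos}, the formula
$$|a|^2:=\sup_{\|y\|=1}\big(2\|a\odot y\|^2+R(a\odot y,a\odot y)\big)$$
defines a norm. Up to absolute constants, $|a|^2$ equals $\rho(a)+\|a\|^2$. Since $\rho(a^{(3)})=\rho(a)^3$, polarization gives
\begin{equation}\label{est}
\|a\bx b\|+\|Q(a,b)\|\le C|a||b|,\qquad|\{a,b,c\}|\le C|a||b||c|.
\end{equation}
We say that $a_n$ converges {\it boundedly} if it converges in $\HH$ and $\sup|a_n|<\infty$. By \eqref{est}, the product extends to such limits, and they form a triple system. Under bounded convergence, $a_n\bx b_n$ and $Q(a_n,b_n)$ converge strongly.

Iterating this extension up to the first uncountable ordinal, we obtain a triple system $\A\subset\HH$ that is closed under bounded convergence. It is complete for $|\cdot|$. Identities and inequalities that are preserved by bounded convergence extend to $\A$.

For $a\in\A$ and polynomials $f,g,h$ in a variable $t$,
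\begin{equation}\label{calc}
\{f(T_a)a,g(T_a)a,h(T_a)a\}=(tf\bar gh)(T_a)a,\qquad\rho(g(T_a)a)\le\sup_{\operatorname{spec}T_a}|t||g|^2.
\end{equation}
By bounded approximation, $g(T_a)a\in\A$ and \eqref{calc} holds for all bounded Borel functions.

Let $\NN$ be the von Neumann algebra generated by the operators $a\bx b$, and let $\HH_0$ be their joint kernel.

\begin{lemma}\label{centre}
{\rm(i)} The commutant $\NN'$ is commutative on $\HH_0^\perp$.

{\rm(ii)} A projection $\Pi\in\NN'$ maps $\A$ into $\A$. It satisfies $\Pi\{a,b,c\}=\{\Pi a,\Pi b,\Pi c\}$ and $\Pi a\bx(1-\Pi)b=0$.

{\rm(iii)} If $a\in\A$ and $\rho(a)=0$, then $a\in\HH_0$.
\end{lemma}

\pf (i) Let $S\in\NN'$. The expression $\la Q(b,d)Sy,z\ra=\overline{\la S\{y,b,z\},d\ra}$ is symmetric in $y,z$. Hence $Q(b,d)S=S^*Q(b,d)$. It follows that $Q(b,d)[S,S']=0$ for $S,S'\in\NN'$. The joint kernel of the operators $Q(b,d)$ is $\HH_0$.

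(ii) Let $a\in\A$, and choose $a_n\in\A$ converging to $\Pi a$ in $\HH$. For large $L$, let $g$ be the indicator of $\{|t|>L\}$. Put $u_n=g(T_{a_n})a_n$ and $v_n=(g/t)(T_{a_n})a_n$. Then $u_n=\{u_n,v_n,u_n\}$ and $|v_n|\le CL^{-1/2}$. So, for $L$ large enough,
$$|\la u_n,\Pi a\ra|=|\la Q(v_n,a)\Pi u_n,u_n\ra|\le\tfrac12\|u_n\|^2 .$$
Since $\|u_n\|^2=\la u_n,a_n\ra$, we get $\|u_n\|\le2\|a_n-\Pi a\|\to0$. Thus $a_n-u_n\to\Pi a$ boundedly, and $\Pi a\in\A$. The identities follow because $\Pi$ commutes with all $a\bx b$ and $Q(b,d)$.

(iii) Let $S=y\bx z$. Since $Q_a=0$, the Jordan identity gives $Q(Sa,a)=0$. By Lemma~\ref{bound}, $\|T_{a+\eps Sa}\|=\|Q_{a+\eps Sa}\|=O(|\eps|^2)$ for complex $\eps$. Hence $a\bx Sa=0$, and $\|Sa\|^2=\la\{a,Sa,y\},z\ra=0$.\qed

A {\it tripotent} of sign $\epsilon=\pm1$ is an element $c\ne0$ of $\A$ with $c^{(3)}=\epsilon c$. For example, $g(T_a)a$ is a tripotent or zero if $g=|t|^{-1/2}\chi_\Delta$ and $\Delta$ lies in $(\delta,\infty)$ or $(-\infty,-\delta)$, with $\delta>0$. We call these the spectral tripotents of $a$.

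The Peirce space $\A_j(c)$, $j=0,1,2$, is the eigenspace of $\epsilon T_c$ for the eigenvalue $j/2$. We call $c$ {\it minimal} if $\A_2(c)=\C c$, and we call $p,q$ {\it orthogonal} if $p\bx q=0$. The fixed points of $\epsilon Q_c$ form a real Jordan algebra $J$ with product $\epsilon\{y,c,z\}$, unit $c$ and an associative inner product. Moreover $\A_2(c)=J+iJ$.

As in \eqref{calc}, $J$ contains the bounded Borel functions of its elements. So a non-minimal $c$ splits as $c=p+q$, where $p,q$ are nonzero orthogonal idempotents of $J$. Let $J_{pq}\subset J$ denote their joint Peirce space.

\begin{proposition}\label{irr}
Let a triple system have $R\ne0$ and irreducible $\NN$. Then $J_{pq}\ne0$ for every splitting $c=p+q$. Furthermore, $\A=\HH$ and $\|\{a,b,c\}\|\le C\|a\|\|b\|\|c\|$. There is a real $w\ne0$ such that every tripotent is a finite sum of orthogonal minimal ones, each of sign $\operatorname{sgn}w$ and squared norm $|w|$. One of the following holds:

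{\rm(I)} $Q_ay=w^{-1}\la a,y\ra a$ for all $a,y$;

{\rm(II)} there is a non-minimal tripotent.

\noindent If $R\ge0$ as a form, then {\rm(I)} holds and $w>0$.
\end{proposition}

\pf Suppose that $J_{pq}=0$. Then $Q(p,q)=0$, so $q$ belongs to
$$Z:=\{z\in\A:Q(p,z)=0\}\subset\A_0(p).$$
Write $\A_j=\A_j(p)$, and let $z\in Z$. For $y\in\A_1$, the Jordan identity gives
$$\tfrac\epsilon2\,z\bx y=[z\bx y,p\bx p]=\{z,y,p\}\bx p-p\bx\{y,z,p\}=0.$$
Also $z\bx\A_2=0$ by the Peirce rules.

Let $u\in\A_1+\A_2$. The form $\la\{u,y,z\},y'\ra$ is symmetric in $y,y'$. By the above, it vanishes if $y$ or $y'$ lies in $\A_1+\A_2$. By the Peirce rules, it vanishes if both lie in $\A_0$. So $Q(u,z)=0$. Since $\{a,b,p\}\in\A_1+\A_2$, we obtain
$$\{p,y,\{a,b,z\}\}=\{a,b,\{p,y,z\}\}-\{\{a,b,p\},y,z\}+\{p,\{b,a,y\},z\}=0.$$
Thus the closure of $Z$ is $\NN$-invariant, contains $q$ and is orthogonal to $p$. This contradicts irreducibility.

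Now let $c=p+q$ have sign $+1$. An odd function of a nonzero element of $J_{pq}$ provides $s\in J_{pq}$ with $s^3=s\ne0$. Then $s^2=p'+q'$, with idempotents $p'\le p$ and $q'\le q$. We have $Q_sp'=q'$ and $\|p'\|^2=\|q'\|^2=\|s\|^2/2=:\delta$. For $F=s\odot s-4p'\odot q'$ we compute
\begin{equation}\label{minor}
R(F,F)=2\delta-8\delta=-6\delta,\qquad\|F\|^2=12\delta^2 .
\end{equation}
By \eqref{pos}, $\delta\ge1/2$. So $\|p\|^2\ge1/2$ and $\|q\|^2\ge1/2$. For a tripotent $c$ of sign $-1$, \eqref{pos} with $F=c\odot c$ gives $\|c\|^2\ge1$. In both cases repeated splitting terminates, and $c$ is a finite sum of orthogonal minimal tripotents. If $R\ge0$, the sign $-1$ is impossible, and \eqref{minor} excludes any splitting.

Tripotents exist because $R\ne0$. For minimal $c$, put $w(c)=\epsilon\|c\|^2$. Then $Q_cy=\la c,y\ra c/w(c)$. The symmetry of $R$ shows that $w(c)=w(c')$ whenever $\la c,c'\ra\ne0$. The operators $e^{itT_a}$ are unitary automorphisms of $\A$. So the minimal tripotents with a given value of $w$ span a dense subspace, and therefore $w$ is constant.

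Considering the spectral tripotents of $a$, we now get $\rho(a)\le\|a\|^2/|w|$. Thus $|\cdot|$ is equivalent to $\|\cdot\|$. This gives $\A=\HH$ and the bound on the product. Finally, suppose that all tripotents are minimal. By \eqref{calc} and Lemma~\ref{centre}(iii), every $a$ is then a multiple of a minimal tripotent, and (I) follows.\qed

We return to our process. Choose a countable dense $\mathbb Q$-subspace $\Phi_0\subset\Phi$ closed under both products. By \eqref{var}, we may replace $\Phi$ with the real span of $\Phi_0$. By Lemma~\ref{centre}(i) and reduction theory \cite[Sect.~IV.8]{Ta},
\begin{equation}\label{dirint}
H_\C=\HH_0\oplus\int_X^\oplus\HH_x\,\sigma(dx).
\end{equation}
On the second summand $\NN'$ is the diagonal algebra $L^\infty(\sigma)$, and $\NN$ acts irreducibly on almost every fibre. We give each atom mass one.

For almost every $x$, the function $\la\{a,b,c\}(x),d(x)\ra$ has the symmetries of $R$. So it depends only on the values of $a,b,c,d$ at $x$. This defines a triple product, with a form $R_x\ne0$, on the span of the values at $x$ of elements of $\Phi_0$. The Jordan identity and \eqref{rho} are inherited.

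Let $\Pi_\Delta$ denote multiplication by $\chi_\Delta$. By Lemma~\ref{centre}(ii) and \eqref{pos},
$$\int_\Delta R_x(F,F)\,\sigma(dx)\ge-\|(\Pi_\Delta\otimes\Pi_\Delta)F\|^2 .$$
At an atom, this is \eqref{pos} for $R_x$. If $\Delta$ has no atoms, partition it into small sets. The sum of the corresponding right-hand sides tends to zero, so $R_x\ge0$ almost everywhere on $\Delta$. Hence Proposition~\ref{irr} applies to almost every fibre. Off the atoms, (I) holds with $w>0$. If $x$ is an atom, then $\HH_x\subset\A$.

\section{The neutral operators}\label{neutral}

The operators $a\mapsto u\circ a$ may be unbounded, so their compatibility with \eqref{dirint} needs a proof. Let $\Pi=\Pi_\Delta$, and put $\bar\Pi a:=\overline{\Pi\bar a}$. This is again a projection in $L^\infty(\sigma)$.

\begin{lemma}\label{real}
The form $(\Pi(u\circ a),b)$ is totally symmetric on $\Phi$, and $\bar\Pi=\Pi$.
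\end{lemma}

\pf Fix $u\in\Phi$. By (E), the series $m_t:=M(itu)$ converges in $H_\C$ for small real $t$. Put
$$W_t(a,b):=\frac{\E\,\omega_a\omega_be^{it\omega_u}}{\E\,e^{it\omega_u}}-(m_t,a)(m_t,b).$$
This form is bounded on $H_\C$, because $|e^{it\omega_u}|=1$. For $a,b\in\Phi_\C$ it equals $k''(itu)(a,b)$. So \eqref{var} gives
$$(m_t,a\circ b)=W_t(a,b)-(a,b)-([a,m_t,b],m_t)=:\beta_t(a,b).$$
The left-hand side is admissible by \eqref{adm}. The right-hand side is defined on $\A$ and is continuous under bounded convergence. Hence $\beta_t$ is admissible on $\A$.

By \eqref{calc} and Lemma~\ref{centre}(iii), each element of $\Pi\A$ is a bounded limit of cubes of elements of $\Pi\A$. Lemma~\ref{orth} therefore gives $\beta_t((1-\Pi)a,\bar\Pi b)=0$. The same holds with $\Pi$ and $\bar\Pi$ exchanged, so
$$\beta_t(\Pi a,b)=\beta_t(a,\bar\Pi b).$$
For $h\in\A$ and $b\in\Phi$ we have $m_t=O(t)$ and
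$$\beta_t(h,b)=it\,\E\,\omega_h\omega_b\omega_u+O(t^2)=it(h,u\circ b)+O(t^2).$$
Differentiating at $t=0$, we obtain
$$(\Pi(u\circ a),b)=(\bar\Pi(u\circ b),a),\qquad u,a,b\in\Phi.$$
The left side is symmetric in $u,a$, and the right side is symmetric in $u,b$. So both are totally symmetric, and $\Pi(u\circ a)=\bar\Pi(u\circ a)$.

Suppose that $\Pi\bar\Pi=0$. Then $\Pi(u\circ a)=0$ for all $u,a$. By \eqref{gauss},
\begin{equation}\label{comm}
2[a,b,c]-2[b,a,c]=a\circ(b\circ c)-b\circ(a\circ c).
\end{equation}
Hence $\Pi[a,b,c]=\Pi[b,a,c]$ on $\Phi$, and so on $\A$. Taking $a=c\in\Pi\A$ and $b=\bar a$ gives $a^{(3)}=0$. Thus $\Pi=0$ by Lemma~\ref{centre}(iii). In general, apply this to $\Pi(1-\bar\Pi)$ and conjugate.\qed

Thus \eqref{dirint} is the complexification of a real decomposition
$$H=H_0\oplus\int_X^\oplus H_x\,\sigma(dx).$$
Let $\Phi_x\subset H_x$ be the real span of $\{a(x):a\in\Phi_0\}$. The form $((a\circ b)(x),c(x))$ is totally symmetric for almost every $x$. So $\circ$ descends to $\Phi_x$, where Lemma~\ref{ident} continues to hold. The same is true for the projection of $\Phi$ onto $H_0$.

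\begin{proposition}\label{wish}
Let $x$ be an atom of type {\rm(II)}. Then $ab:=\frac12a\circ b$ extends to $H_x$ and makes it one of the Jordan algebras in {\rm(W)}. We have $(a,b)=w\operatorname{tr}(ab)$ with $w$ as in \eqref{gind}, and
\begin{equation}\label{jtp}
[a,b,c]=(ab)c+a(bc)-b(ac).
\end{equation}
\end{proposition}

\pf We work in the fibre, where the triple product is bounded. Define
\begin{align*}
D(a,b,c,d)&:=\tfrac12\kappa_4(a,b,c,d)-\tfrac14\big((a\circ b,c\circ d)+(a\circ c,b\circ d)+(a\circ d,b\circ c)\big)\\
&\phantom{:}=\tfrac12\big(R(a,c;b,d)+R(b,c;a,d)\big)-\tfrac14(a\circ b,c\circ d).
\end{align*}
The first expression shows that $D$ is totally symmetric. The second, with \eqref{adm}, shows that each $D(a,b,\cdot,\cdot)$ is admissible. Formula \eqref{jtp} is equivalent to $D=0$.

\smallskip{\it Step 1: a domain containing tripotents.} For $a\in\Phi_x$ and large $C$, put
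$$\|a\|_4^4:=\kappa_4(a,a,a,a)+C\|a\|^4 .$$
This is comparable to $\|a\circ a\|^2+\|a\|^4$. It is convex, because $\kappa_4(a,a,b,b)=\|a\circ b\|^2+2R(a,b;a,b)$. So $\|\cdot\|_4$ is a norm. Let $\B$ be the complexified completion of $\Phi_x$ in this norm.

The product $\circ$ maps $\B\times\B$ boundedly into $\HH_x$. The symmetry of $(a\circ b,c)$ shows that $\B$ embeds in $\HH_x$. We also have
\begin{equation}\label{four}
\|b\|_4\le C\big(\|b\|+\sup\{\|u\circ b\|:u=\bar u,\ \|u\|_4\le1\}\big).
\end{equation}
By \eqref{der} and \eqref{four}, the triple product is bounded on $\B$. Thus \eqref{der} and the properties of $D$ extend to $\B$.

Let $a,u\in\B$ with $u$ real. The commutator of $b\mapsto u\circ b$ with $T_a$ is $(u\circ a)\bx a-a\bx(u\circ a)$. Its norm on $\HH_x$ is at most $C_a\|u\|_4$. Duhamel's formula and \eqref{four} give $\|e^{itT_a}a\|_4\le C_a(1+|t|)$. By Fourier inversion, $g(T_a)a\in\B$ for every $g\in C_0^\infty(\R)$.

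By Proposition~\ref{irr}, the spectral measure of $T_a$ at $a$ is discrete away from zero. So $\B$ contains the spectral tripotents of its elements. Since $\B$ is dense and (I) fails, $\B$ contains a non-minimal tripotent $c$.

The Peirce projections of tripotents in $\B$ preserve $\B$. The elements of the algebra $J$ of $c$ have finite spectrum, so their spectral idempotents are polynomials in them. Hence the splittings of Proposition~\ref{irr} can be carried out inside $\B$. We obtain a {\it triangle} in $\B$, that is, orthogonal minimal tripotents $p,q$ together with $s\in J_{pq}$ such that $s^2=p+q$.

\smallskip{\it Step 2: $D(p,p,p,\bar p)=0$ for each triangle.} Up to the sign of the product, $p,s,q$ span the triple system of complex symmetric $2\times2$ matrices. In it, $p+zs+z^2q$ and $\bar z^2p-\bar zs+q$ are multiples of orthogonal tripotents, for each $z\in\C$. By Lemma~\ref{orth},
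$$D(a,b,\,p+zs+z^2q,\,z^2\bar p-z\bar s+\bar q)=0.$$
Comparing the coefficients of $1$, $z$ and $z^2$, we get
\begin{gather*}
D(a,b,p,\bar q)=0,\qquad D(a,b,p,\bar s)=D(a,b,s,\bar q),\\
D(a,b,p,\bar p)+D(a,b,q,\bar q)=D(a,b,s,\bar s).
\end{gather*}
By symmetry of $D$, the first relation gives $D(p,p,q,\bar q)=0$. The first two give $D(p,s,p,\bar s)=D(p,s,s,\bar q)=0$. The third, with $a=b=p$, now proves the claim.

\smallskip{\it Step 3: $D=0$.} Let $\Sigma$ be the set of first vertices $p$ of triangles in $\B$. It is invariant under the automorphisms $\exp(a\bx b-b\bx a)$, $a,b\in\B$. So its span is dense in $\HH_x$.

Let $F$ be $D$ with at most two arguments fixed in $\B$. Suppose that $F(p,\dots,p,\bar p)=0$ on $\Sigma$. We claim that
$$F(v,p,\dots,p,\bar p)=0\qquad\text{for all }v\in\B,\ p\in\Sigma .$$
For $v\in\C p$ this is the assumption. For $v$ in the Peirce $0$-space of $p$ it is Lemma~\ref{orth}. For $v$ in the Peirce $1$-space, the curve $\exp(2\epsilon t(v\bx p-p\bx v))p$ lies in $\Sigma$ and has initial velocity $v$. Differentiating along it gives
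$$jF(v,p,\dots,p,\bar p)+F(p,\dots,p,\bar v)=0,$$
where $j\ge1$ is the number of arguments equal to $p$. Replacing $v$ by $iv$ shows that both terms vanish. This proves the claim.

Starting from Step 2 and using the claim three times, we get $D(a,b,c,\bar p)=0$ for all $a,b,c\in\B$. For $a,b,c\in\Phi_x$, the functional $D(a,b,c,\cdot)$ is continuous on $\HH_x$. Hence $D=0$.

\smallskip{\it Step 4: the algebra.} By \eqref{jtp}, $\|a^2\|^2=R(a,a;a,a)$ for real $a$. So $w>0$, and the product $ab$ extends boundedly to $H_x$. Let $L_a$ denote multiplication by $a$. Formula \eqref{der} with $u=b=a$ becomes $[L_a,L_{a^2}]=-2[L_a,L_{a^2}]$. Thus $H_x$ is a Jordan algebra with an associative inner product.

The square of a real tripotent is an idempotent, so every nonzero closed subalgebra contains one. Each idempotent is a finite sum of primitive ones. These are minimal tripotents, and so have squared norm $w$. Take a maximal orthogonal family $(e_j)$ of primitive idempotents, of cardinality $r$. By maximality, $H_x$ is the Hilbert sum of the lines $\R e_j$ and the Peirce spaces $H_{ij}$. Here $r\ge2$, and $H_{ij}\ne0$ by Proposition~\ref{irr}.

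Consider a finite-dimensional simple subalgebra whose primitive idempotents are primitive in $H_x$. On its complexification, \eqref{kernel} gives $e^{K(u,\bar v)}=h(u,v)^{-w}$, where $h$ is the generic norm. The components of this kernel are positive definite, since that property extends from $\Phi_\C$ to $\A\supset\HH_x$. The kernel $h^{-w}$, $w>0$, is positive definite exactly when $w$ lies in the set \eqref{gind} formed with the rank and Peirce constant of the subalgebra \cite[Theorem~XIII.2.7]{FK}.

Apply this to the finite-dimensional spin factors in $\R e_i+H_{ij}+\R e_j$. We get $\dim H_{ij}\le2w$. So the corner of $H_x$ determined by finitely many $e_j$ is a finite-dimensional simple Euclidean Jordan algebra. This settles the case $r<\infty$. If $r=\infty$, the Jordan--von Neumann--Wigner classification \cite[Ch.~V]{FK} shows that the corners form an increasing chain of Hermitian matrix algebras over $\R$, $\C$ or $\mathbb H$. Their closure is the Hilbert--Schmidt algebra. Applying the positivity criterion to all corners gives \eqref{gind}.\qed

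\section{The orthogonality measures}\label{measures}

\begin{lemma}\label{flat}
Let $\Al$ be a commutative associative real algebra with a positive semidefinite form satisfying $(ab,c)=(a,bc)$. Suppose that $\Al$ is spanned by countably many elements $a_j$, and that $\|a_j^nb\|\le C_{j,b}^{\,n}n!$ for all $b\in\Al$ and $n\ge1$. Then the Hilbert space of $\Al$ can be written as $H_G\oplus L^2(Y,\nu)$, $a\mapsto(g_a,\varphi_a)$, so that $g_{ab}=0$ and $\varphi_{ab}=\varphi_a\varphi_b$. If $\Al$ has a unit, then $H_G=0$, $\varphi_1=1$ and $\nu$ is finite.
\end{lemma}

\pf The multiplications by the $a_j$ are symmetric and commute on a dense invariant domain of analytic vectors. By Nelson's theorem \cite{Ne}, their closures are self-adjoint and have a joint spectral measure $E$ on $\R^\N$. Let $H_G$ be the range of $E(\{0\})$, and put $Y=\R^\N\setminus\{0\}$.

Since $a_ja_l=a_la_j$, we have $y_jE(dy)a_l=y_lE(dy)a_j$. So the formula $\nu(dy):=y_j^{-2}(E(dy)a_j,a_j)$ on $\{y_j\ne0\}$ defines a measure on $Y$ consistently. Moreover $(E(dy)a_j,a_l)=y_jy_l\,\nu(dy)$ on $Y$. Thus $\int_Yf\,dE\,a_j\mapsto fy_j$ extends to a unitary map from $H_G^\perp$ onto $L^2(\nu)$, and it has the stated properties.\qed

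\noindent{\it Proof of Theorem~\ref{main}}. Let $\theta\in\Phi_0$, and write $M(t\theta)=\sum t^nm_n$. The $m_n\in\Phi_0$ are determined by
\begin{equation}\label{ray}
\frac d{dt}M=\theta+\theta\circ M+[M,\theta,M],\qquad\frac d{dt}k(t\theta)=(M,\theta).
\end{equation}
By (E), $\|m_n\|\le C^n$. Hence $\|m_n(x)\|\le c(x)(2C)^n$ for almost every $x$. Both products act fibrewise. So \eqref{ray} defines convergent series $k_x(t\theta(x))$, and similarly on $H_0$. The Taylor coefficients satisfy
\begin{equation}\label{cum}
\kappa_n(\theta)=\kappa_n^0(\theta)+\int_X\kappa_{n,x}(\theta(x))\,\sigma(dx),
\end{equation}
and the integral converges absolutely. We identify each term.

\smallskip{\it The summand $H_0$.} Here the triple product vanishes, so $\circ$ is associative by \eqref{comm}. The component of $m_n$ is $\theta^{\circ n}/n!$, and $\|\theta^{\circ n}\circ b\|^2=(\theta^{\circ2n},b\circ b)$. Thus Lemma~\ref{flat} applies and gives the cumulants of (G).

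\smallskip{\it Atoms of type {\rm(II)}.} By Proposition~\ref{wish}, the solution of \eqref{ray} is $M=\sum_{n\ge1}t^n\theta^n$. This gives the cumulants of (W).

\smallskip{\it Fibres of type {\rm(I)}.} On $\Al:=\R1\oplus\Phi_x$ define a unital product by
\begin{equation}\label{alg}
ab:=a\circ b-w^{-1}(a,b)1,\qquad a,b\in\Phi_x .
\end{equation}
By \eqref{comm} and (I), it is associative. Let $\tau(a)$ be the coefficient of $1$ in $a$. From \eqref{ray},
\begin{equation}\label{expo}
e^{t\theta}=\tau(e^{t\theta})(1+M(t\theta)),\qquad k_x(t\theta)=-w\log\tau(e^{t\theta}).
\end{equation}
Here and below, $\theta$ is the value at $x$ of an element of $\Phi_0$. In the Hilbert norm of $\R\oplus H_x$ we therefore have $\|\theta^n\|\le C^nn!$. Since $\|a\|^2\le C(\tau(a)^2+|\tau(a^2)|)$, it follows that
\begin{equation}\label{anal}
\|\theta^nb\|\le c_bC_\theta^nn!,\qquad b\in\Al .
\end{equation}

Suppose that $w=-N<0$, so that $x$ is an atom. For a minimal tripotent $c$, \eqref{kernel} gives $e^{K(tc,t\bar c)}=(1+t^2)^N$. Its coefficients are nonnegative, so $N\in\N$. The form $\tau(ab)$ is positive definite. Lemma~\ref{flat} and \eqref{expo} give (B).

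Suppose that $w>0$. On the set of such $x$, multiply $\sigma$ by $w(x)$ and divide the inner products by $w(x)$. We may thus assume that $w=1$. The form $\tau(ab)$ extends to a bilinear form $\tau(a,b)$ on $\R\oplus H_x$ with exactly one positive square.

By \eqref{anal}, $U_\theta(t)b:=\sum(it)^n\theta^nb/n!$ converges for small real $t$ and $b\in\Al_\C$. Multiplying series, we see that $U_\theta(t)$ preserves the Hermitian form $\tau(a,\bar b)$. Also $\tau(U_\theta(t)b,1)=\tau(b,U_\theta(t)1)$ is continuous in $b$. As $\|a\|^2=2|\tau(a,1)|^2-\tau(a,\bar a)$, the operator $U_\theta(t)$ is bounded. The same series show that these operators commute and that $U_\theta(-t)=U_\theta(t)^{-1}$.

By Naimark's theorem \cite{Na}, commuting unitary operators on a Pontryagin space with one positive square have a common eigenvector $v$ with $\tau(v,\bar v)\ge0$. Then $\tau(1,v)\ne0$, and we normalize so that $\tau(1,v)=1$. Differentiating in $t$ shows that $\chi(a):=\tau(a,v)$ is a character of $\Al$. The eigenvalue of $U_\theta(t)$ is $e^{it\chi(\theta)}$.

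We identify $H_x$ with $(\R\oplus H_x)/\R1$. Adding a scalar to $\theta$ changes $\log\tau(e^\theta)$ only by that scalar, which centering removes. There are three cases.

1. {\it $v$ is real and $\tau(v,v)>0$.} The form is negative definite on $v^\perp$. So $\chi(ab)/\tau(v,v)-\tau(ab)$ is positive semidefinite on $\Al$, with Hilbert space $v^\perp$. Lemma~\ref{flat} gives $\R\oplus H_x\cong\R\oplus L^2(\nu)$ and
$$\tau(e^a)=(1+\nu(Y))e^{\chi(a)}-\int e^{\varphi_a}d\nu .$$
Choosing representatives with $\chi(a)=0$, we get (M1).

2. {\it $v$ is real and $\tau(v,v)=0$.} The ideal $\ker\chi$ is dense in $v^\perp$. On it, $-\tau(ab)$ is positive semidefinite, with Hilbert space $v^\perp/\R v$. By Lemma~\ref{flat}, $a\mapsto(-\tau(a),g_a,\varphi_a)$ identifies $H_x\cong v^\perp$ with $\R\oplus H_G\oplus L^2(\nu)$. On $\ker\chi$ we have $\tau(e^a)=1+\tau(a)-k_0(g_a,\varphi_a)$. This is (M2).

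3. {\it $v$ is not real.} Then some eigenvalue has modulus different from one, so $\tau(v,\bar v)=0$. The real and imaginary parts of $v$ span a Lorentzian plane with negative definite complement. With $\gamma=2/\tau(v,v)$, the component of $\tau(ab)$ in this plane is $\operatorname{Re}(\gamma\chi(ab))$. As in case 1, we get $\R\oplus H_x\cong\C\oplus L^2(\nu)$ and
$$\tau(e^a)=\operatorname{Re}(\gamma e^{\chi(a)})-\int e^{\varphi_a}d\nu,\qquad\operatorname{Re}\gamma=1+\nu(Y).$$
Choosing representatives with $\chi(a)=is$, we get (M3).

\smallskip{\it Conclusion of the direct part.} For $\theta\in\Phi_0$, the fibre law of $\theta(x)$ has an exponential moment, and its moments are measurable in $x$. By analytic continuation, $k_x(i\theta(x))$ is measurable. By continuity, so is $k_x(ih(x))$ for every measurable section $h$. So the fibres of type (I) with $w>0$ define a Meixner noise.

Let $\tilde\omega$ be the independent sum of this noise and of the processes (G), (B), (W) found above. Fix $\theta\in\Phi_0$. The L\'evy measure of the noise at $\theta$ is the integral of those of the fibres, so its cumulants are the corresponding integrals in \eqref{cum}. Since \eqref{cum} converges absolutely, the partial sums of $\tilde\omega_\theta$ are bounded in every $L^p$. Hence $\tilde\omega_\theta$ has the same moments as $\omega_\theta$. By (E), it has the same law. Thus the two characteristic functionals agree on $\Phi_0$, and by continuity on $H$.

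\smallskip{\it The converse.} Algebraic direct sums preserve (E) and \eqref{var}, so we treat each class separately. In (G), take bounded $\varphi$, the product $(g,\varphi)\circ(g',\varphi')=(0,\varphi\varphi')$ and the zero triple product. In (W), take $\Phi=H$, $a\circ b=2ab$ and \eqref{jtp}. Then (E) holds, and \eqref{var} follows by differentiation.

For (B) and the fibre processes, reverse the construction above. The algebra $\Al$ is $L^\infty(\pi)$ in (B), $\R\oplus L^\infty(\nu)$ in (M1), and $\C\oplus L^\infty(\nu)$ in (M3). In (M2) it is the unitization of $\R\oplus H_G\oplus(L^2\cap L^\infty)$, with
$$(s,g,\varphi)(s',g',\varphi')=\Big((g,g')+\int\varphi\varphi'd\nu,\,0,\,\varphi\varphi'\Big),\qquad\tau(s,g,\varphi)=-s.$$
On $\ker\tau$ we have $k=-w\log\tau(e^\theta)$, with $w=-N$ or $w=1$. So \eqref{var} holds with $a\circ b=ab-\tau(ab)$ and $[a,b,a]=-\tau(ab)a$.

For a noise, let $\Phi$ consist of the square integrable sections $h$ with $h(x)\in\Al_x$ for which the norm of multiplication by $h(x)$ on $\R\oplus H_x$ is essentially bounded. The products are measurable in $x$, being given by cumulants, and they preserve $\Phi$. For small complex $t$ we have $|k_x(th(x))|\le C\|h(x)\|^2$. This gives (E), and \eqref{var} holds fibrewise.

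It remains to see that $\Phi$ is dense. For any measurable section $h$, the gradient $\nabla k_x(ith(x))$ is measurable. It equals $e^{ith(x)}/\tau(e^{ith(x)})-1$, so its $\varphi$-component is bounded. Its imaginary part divided by $t$ tends to $h(x)$ as $t\to0$. Restricting these sections to suitable sets of finite measure gives a dense subset of $\Phi$.\qed

\begin{remark}\rm
The proof also gives the generating function \eqref{gen}. In (G), $\Psi(u)=\log(1+u)$, with powers taken for $\circ$. In (W), $\Psi(u)=u(1+u)^{-1}$. In (B), and in each fibre of (M),
$$\Psi(u)=\log(1+u)-\tau(\log(1+u))$$
in the algebra \eqref{alg}. For the field \eqref{field}, this algebra is $\R[\theta]/(\theta^2-\lambda\theta+1)$. The three cases of \cite{Ly1} correspond to real, double and complex roots of this quadratic polynomial.
\end{remark}

\end{document}
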